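\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}

\newcommand*{\E}{\mathbb{E}}
\newcommand*{\Prob}{\mathbb{P}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\T}{\mathbb{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{A Short Computer-Free Proof of the\\ Erd\H{o}s Discrepancy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured that for every $C$ and every infinite $\pm1$ sequence
$(x_n)$ some sum $x_d+x_{2d}+\dots+x_{kd}$ exceeds $C$ in absolute value.
Konev and Lisitsa settled the case $C=2$ with a SAT solver, showing that a
longest sequence of discrepancy $2$ has $1160$ terms. Tao then settled all $C$
using deep results on multiplicative functions. We give a short proof of the
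conjecture for $C=2$, and at the same time for every $C$, which needs neither
computation nor multiplicative functions. Its only inputs from analytic number
theory are two classical theorems on primes, due to Dirichlet and Vinogradov.
The proof shows that sequences of discrepancy at most $C$ have bounded length,
but it does not recover the exact value $1160$.
\end{abstract}

\section{Introduction}
Discrepancy theory asks how evenly a set can be coloured with $+1$ and $-1$
when evenness is tested on a prescribed family of subsets. For the family of
all arithmetic progressions in $\{1,\dots,n\}$, Roth~\cite{Roth} showed by a
Fourier-analytic mean square estimate that an imbalance of order $n^{1/4}$
cannot be avoided. Erd\H{o}s~\cite{Erdos} and \v{C}udakov~\cite{Cudakov} asked
whether the imbalance remains unbounded when only the \emph{homogeneous}
progressions $d,2d,\dots,kd$ are tested. Here the growth can be as slow as
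logarithmic~\cite{BCC}. The question was studied intensively in the fifth
Polymath project~\cite{Polymath}.

A sequence of discrepancy $1$ has at most $11$ terms, as can be checked by
hand. Konev and Lisitsa~\cite{KL1,KL2} proved that for discrepancy $2$ the
maximal length is $1160$, and deduced the conjecture for $C=2$. The smallest
unsatisfiability certificate reported in~\cite{KL2} occupies about $850$~MB.
They also showed that multiplicative and completely multiplicative sequences
of discrepancy $3$ have maximal length $127\,645$ (see also~\cite{LGS}).

Tao~\cite{TaoEDP} proved the conjecture for all $C$; an exposition is given
in~\cite{Sound}. His is the only computer-free proof that we know of, even for
$C=2$. It has three stages. A reduction from~\cite{Polymath} replaces the
sequence by a random completely multiplicative function. The logarithmically
averaged Elliott theorem~\cite{TaoElliott} forces this function to resemble a
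twisted character $\chi(n)n^{it}$. A separate analysis then excludes such
functions. The second stage rests on Tao's entropy decrement argument and on
the work of Matom\"aki, Radziwi\l\l{} and Tao on multiplicative functions in
short intervals~\cite{MR,MRT}.

In this article we keep the entropy decrement argument, in a form that is
proved in full in half a page, and dispense with the Elliott theorem, the
short interval theorems and the analysis of characters. We encode a sequence
of bounded discrepancy by one probability measure $\sigma$ on the circle, for
which $\int\alpha^{-2}\,d\sigma$ is finite. Entropy shows that $\sigma$ has an
atom at some $1/q$, and that reduced fractions with equal denominators have
equal masses. An elementary inequality then shows that each of the points
$1/q^2,1/q^3,\dots$ contributes at least as much to the integral as $1/q$
does, which is absurd.

The result goes beyond~\cite{KL2} in covering every $C$. It falls short
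of~\cite{KL2} in giving no numerical bound: the exact lengths $1160$ and
$127\,645$ are \emph{not} reproved here.

Several ideas are borrowed. The averaging over common differences comes
from~\cite{Polymath} (see also~\cite{Fra}), its combination with logarithmic
averaging from~\cite{TaoEDP}, and the passage to a stationary process from
Furstenberg~\cite{Fur}. Proposition~\ref{prop:entropy} is a version of the
argument of~\cite{TaoElliott} as refined by Tao and Ter\"av\"ainen~\cite{TT},
including its use of a Pinsker-type inequality. A variant that treats one
prime at a time was given by McNamara~\cite{McN}.
Theorem~\ref{th:measure}(c) is a two-point analogue of the structure theorems
for multiplicative functions in~\cite{TT} and~\cite{FH}.
Frantzikinakis~\cite{Fra} used such theorems to avoid short interval estimates
in weighted discrepancy problems, under hypotheses that exclude the unweighted
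case. Contributions from the successive powers of a modulus are also added up
in the last stage of~\cite{TaoEDP}, following~\cite{BCC,Polymath}. What we
believe to be new is the observation that the inequality of
Theorem~\ref{th:measure}(b), together with part~(c), finishes the proof.

Section~\ref{sec:prelim} states the classical facts that we use.
Section~\ref{sec:encoding} constructs $\sigma$ and establishes its properties.
The conjecture is deduced in Section~\ref{sec:results}, and
Section~\ref{sec:conclusions} comments on the proof. One routine limiting
argument is given in the appendix.

\section{Preliminaries}\label{sec:prelim}
The background falls under three headings: discrepancy, entropy, and Fourier
analysis on the circle. Throughout, $p$ denotes a prime and logarithms are
natural.

\subsection{Discrepancy of $\pm1$ Sequences}
A finite or infinite $\pm1$ sequence $x_1,x_2,\dots$ has \emph{discrepancy at
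most $C$} if $|\sum_{i=1}^k x_{id}|\le C$ for all positive integers $k,d$ such
that $x_{kd}$ is defined. For an infinite sequence, subtracting two such sums
gives
\begin{equation}\label{eq:segment}
 \Bigl|\sum_{j=1}^k x_{d(n+j)}\Bigr|\le 2C\qquad\text{for all } d,n,k\ge1.
\end{equation}

\begin{example}[\cite{BCC}]\label{ex:bcc}
Let $x_{3^am}$ be $+1$ if $m\equiv1\pmod 3$ and $-1$ if $m\equiv2\pmod 3$.
Among $x_1,\dots,x_n$, the terms with a given exponent $a$ add up to $1$ if
$\lfloor n/3^a\rfloor\equiv1\pmod3$, and to $0$ otherwise. So $x_1+\dots+x_n$
is the number of ternary digits of $n$ equal to $1$. Each power of $3$
contributes little, but the contributions accumulate without bound.
\end{example}

\subsection{Entropy}
For random variables $U,V$ with finitely many values, $H(U)$ is the Shannon
entropy, $H(U\mid V)=H(U,V)-H(V)$ is the conditional entropy, and
$I(U;V)=H(V)-H(V\mid U)$ is the mutual information. Conditional entropy is
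non-negative, further conditioning cannot increase it, and a $\pm1$ variable
has entropy at most $\log2$~\cite[Chapter~2]{CT}. If $V$ and $W$ are
independent, it follows that
\begin{equation}\label{eq:info}
 H(U\mid W)-H(U\mid V,W)=H(V\mid W)-H(V\mid U,W)\ge I(U;V).
\end{equation}
We use Pinsker's inequality~\cite[Lemma~11.6.1]{CT} in the following form. If
$V'$ has the same law as $V$ and is independent of $U$, and $g$ takes values
in $[-1,1]$, then
\begin{equation}\label{eq:pinsker}
 \bigl(\E\,g(U,V)-\E\,g(U,V')\bigr)^2\le 2I(U;V).
\end{equation}

\subsection{Fourier Coefficients and Primes}
Let $\T=\mathbb{R}/\Z$, identified with $[0,1)$, and let
$e(\alpha)=e^{2\pi i\alpha}$. A probability measure $\sigma$ on $\T$ is
determined by its Fourier coefficients $\int e(h\alpha)\,d\sigma(\alpha)$ with
$h\ge1$. By Herglotz's theorem~\cite[Section~I.7]{Katz}, every stationary
sequence $X_0,X_1,\dots$ of $\pm1$ random variables has a \emph{spectral
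measure}: a probability measure $\sigma$ on $\T$ with
$\E X_iX_j=\int e((j-i)\alpha)\,d\sigma(\alpha)$ for all $i,j$. Thus, for
finite sums with complex coefficients,
\begin{equation}\label{eq:spectral}
 \E\Bigl|\sum_j c_jX_j\Bigr|^2
 =\int\Bigl|\sum_j c_je(j\alpha)\Bigr|^2d\sigma(\alpha).
\end{equation}

We need two theorems on primes, both as $y\to\infty$.
\begin{itemize}
\item \emph{Dirichlet's theorem}, in the form due to
Mertens~\cite[Chapter~4]{MV}: if $b$ is coprime to $q$, then
$\sum_{p\le y,\;p\equiv b\ (\mathrm{mod}\ q)}1/p=(\log\log y)/\varphi(q)+O_q(1)$.
\item \emph{Vinogradov's theorem}~\cite{Vin}, \cite[Chapter~21]{IK}: if
$\alpha$ is irrational, then $\sum_{p\le y}e(p\alpha)=o(y/\log y)$. By partial
summation, $\sum_{p\le y}e(p\alpha)/p=o(\log\log y)$.
\end{itemize}
Put $L(y)=\sum_{p\le y}1/p$. Let $F_q\subset\T$ be the set of the $\varphi(q)$
reduced fractions with denominator $q$, so that $F_1=\{0\}$. For
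$\alpha\in F_q$ the map $b\mapsto b\alpha$ is a bijection from the reduced
residues modulo $q$ to $F_q$. Hence, for each integer $h\ge1$,
\begin{equation}\label{eq:primes}
 \lim_{y\to\infty}\frac1{L(y)}\sum_{p\le y}\frac{e(ph\alpha)}{p}=
 \begin{cases}
  0&\text{if $\alpha$ is irrational,}\\[2pt]
  \frac1{\varphi(q)}\sum_{\beta\in F_q}e(h\beta)&\text{if }\alpha\in F_q.
 \end{cases}
\end{equation}

\section{Spectral Encoding of the Discrepancy Problem}\label{sec:encoding}
Throughout this section we suppose that $(x_n)$ is an infinite $\pm1$ sequence
of discrepancy at most $C$. We read it along a random homogeneous progression,
starting from a random place: think of $X_j=x_{d(n+j)}$ and $R_a=n\bmod a$,
with $d$ and $n$ random. Suitable distributions for $d$ and $n$ give, in the
limit, the following object. The construction is in Appendix~\ref{sec:proofs}.

\begin{proposition}\label{prop:process}
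There are random variables $X_j\in\{-1,+1\}$, for $j\ge0$, and
$R_a\in\Z/a\Z$, for $a\ge1$, with the following properties.
\begin{enumerate}
\item[(i)] Almost surely, $|X_1+\dots+X_k|\le2C$ for all $k$.
\item[(ii)] The joint law is unchanged when every $X_j$ is replaced by
$X_{j+1}$ and, simultaneously, every $R_a$ by $R_a+1$.
\item[(iii)] Each $R_a$ is uniform, and the $R_p$ with $p$ prime are
independent.
\item[(iv)] For each $a$, the law of $(X_{aj})_{j\ge0}$ conditional on $R_a=0$
equals the unconditional law of $(X_j)_{j\ge0}$.
\end{enumerate}
\end{proposition}

By (ii), the sequence $(X_j)$ is stationary. Let $\sigma$ be its spectral
measure, and put
\[
 \rho(h)=\E X_0X_h=\int e(h\alpha)\,d\sigma(\alpha).
\]
Property (iv) gives $\rho(h)=\E(X_0X_{ph}\mid R_p=0)$. We first show that for
most primes the conditioning hardly matters. The reason is that every prime
for which it matters uses up a share of the entropy of $(X_j)$.

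\begin{proposition}\label{prop:entropy}
For every $h\ge1$,
\[
 \sum_p\frac{(\rho(ph)-\rho(h))^2}{p}\le2(h+1)\log2.
\]
\end{proposition}
\begin{proof}
Put $m=h+1$ and $B_p=(X_1,\dots,X_{mp})$. For $r\in\Z/p\Z$ let
$g(B_p,r)=X_jX_{j+ph}$, where $j\in\{1,\dots,p\}$ is determined by
$r+j\equiv0\pmod p$. By (ii), (iii) and (iv),
\[
 \E\,g(B_p,R_p)=\sum_{j=1}^p\E\bigl(\mathbf1_{R_p+j=0}\,X_jX_{j+ph}\bigr)
 =p\,\E\bigl(\mathbf1_{R_p=0}\,X_0X_{ph}\bigr)=\rho(h).
\]
If $R_p$ is replaced by a uniform residue independent of $B_p$, the
expectation becomes $\frac1p\sum_{j=1}^p\E X_jX_{j+ph}=\rho(ph)$. So
(\ref{eq:pinsker}) gives
\begin{equation}\label{eq:rhoI}
 (\rho(ph)-\rho(h))^2\le2I(B_p;R_p).
\end{equation}

Let $W_p$ be the tuple of the residues $R_\ell$ for all primes $\ell<p$, and
put
\[
 \eta_p(k)=\frac1kH(X_1,\dots,X_k\mid W_p)
 =\frac1k\sum_{j=1}^kH(X_j\mid X_1,\dots,X_{j-1},W_p).
\]
Then $0\le\eta_p(k)\le\log2$. Adding $1$ to every entry of $W_p$ is a
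bijection, so (ii) gives
\begin{align*}
 H(X_{j+1}\mid X_1,\dots,X_j,W_p)&\le H(X_{j+1}\mid X_2,\dots,X_j,W_p)\\
 &=H(X_j\mid X_1,\dots,X_{j-1},W_p).
\end{align*}
Thus $\eta_p(k)$ is the average of the first $k$ terms of a non-increasing
sequence, and so is itself non-increasing in $k$.

Let $p'$ be the prime following $p$. Then $W_{p'}=(W_p,R_p)$, and $R_p$ is
independent of $W_p$ by (iii). Hence (\ref{eq:info}) yields
\[
 \frac{I(B_p;R_p)}{mp}\le\eta_p(mp)-\eta_{p'}(mp)
 \le\eta_p(mp)-\eta_{p'}(mp').
\]
The right-hand side telescopes, so $\sum_pI(B_p;R_p)/p\le m\log2$. Now
apply~(\ref{eq:rhoI}).
\end{proof}

The next theorem collects all that we need to know about $\sigma$. We write
$\lambda$ for Lebesgue measure on $\T$ and $\delta_\beta$ for the unit mass at
$\beta$.

\begin{theorem}\label{th:measure}
The probability measure $\sigma$ has the following properties.
\begin{enumerate}
\item[(a)] $\sigma(\{0\})=0$ and
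$\int_{(0,1)}\alpha^{-2}\,d\sigma(\alpha)\le8\pi^2C^2$.
\item[(b)] For every $\beta\in\T$ and every integer $a\ge1$,
\[
 \sigma(\{\beta\})\le a\,\sigma(\{\alpha\in\T:a\alpha=\beta\}).
\]
\item[(c)] There are non-negative numbers $c,w_1,w_2,\dots$ such that
\[
 \sigma=c\lambda+\sum_{q\ge1}w_q\sum_{\beta\in F_q}\delta_\beta.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Write $D_k(\alpha)=\sum_{j=1}^ke(j\alpha)$.

(a) By (i) and (\ref{eq:spectral}), $\int|D_k|^2\,d\sigma\le4C^2$ for all $k$.
As $D_k(0)=k$, this forces $\sigma(\{0\})=0$. For $0<\alpha<1$,
\[
 \lim_{K\to\infty}\frac1K\sum_{k=1}^K|D_k(\alpha)|^2
 =\lim_{K\to\infty}\frac1K\sum_{k=1}^K\frac{\sin^2\pi k\alpha}{\sin^2\pi\alpha}
 =\frac1{2\sin^2\pi\alpha}\ge\frac1{2\pi^2\alpha^2},
\]
and Fatou's lemma gives the stated bound.

(b) The event $R_a=0$ has probability $1/a$, so by (iv)
\begin{align*}
 \E\Bigl|\sum_{j=1}^ke(-j\beta)X_j\Bigr|^2
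 &=a\,\E\Bigl(\mathbf1_{R_a=0}\Bigl|\sum_{j=1}^ke(-j\beta)X_{aj}\Bigr|^2\Bigr)\\
 &\le a\,\E\Bigl|\sum_{j=1}^ke(-j\beta)X_{aj}\Bigr|^2.
\end{align*}
By (\ref{eq:spectral}), this says that
\[
 \int|D_k(\alpha-\beta)|^2\,d\sigma(\alpha)
 \le a\int|D_k(a\alpha-\beta)|^2\,d\sigma(\alpha).
\]
Divide by $k^2$ and let $k\to\infty$. The functions $|D_k|^2/k^2$ are bounded
by $1$ and tend pointwise to the indicator of $\{0\}$, so dominated
convergence gives (b).

(c) Fix $h\ge1$. By the Cauchy--Schwarz inequality and
Proposition~\ref{prop:entropy},
\[
 \Bigl|\frac1{L(y)}\sum_{p\le y}\frac{\rho(ph)}p-\rho(h)\Bigr|^2
 \le\frac{2(h+1)\log2}{L(y)},
\]
which tends to $0$. Therefore, by (\ref{eq:primes}) and dominated convergence,
\[
 \rho(h)=\lim_{y\to\infty}\int\frac1{L(y)}\sum_{p\le y}\frac{e(ph\alpha)}p\,
 d\sigma(\alpha)
 =\sum_{q\ge1}\frac{\sigma(F_q)}{\varphi(q)}\sum_{\beta\in F_q}e(h\beta).
\]
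Take $w_q=\sigma(F_q)/\varphi(q)$, and let $c$ be the $\sigma$-measure of the
irrationals. The two sides of (c) are then probability measures with the same
Fourier coefficients for all $h\ge1$, so they are equal.
\end{proof}

\section{Results}\label{sec:results}
It remains to observe that no probability measure has all three properties.
As in Example~\ref{ex:bcc}, the obstruction comes from the powers of a single
integer.

\begin{theorem}\label{th:main}
For every $C$, no infinite $\pm1$ sequence has discrepancy at most $C$.
Moreover, the finite $\pm1$ sequences of discrepancy at most $C$ have bounded
length.
\end{theorem}
\begin{proof}
Suppose that an infinite sequence of discrepancy at most $C$ exists, and apply
Theorem~\ref{th:measure}. Part (a) forces $c=0$ and $w_1=0$ in part (c). As
$\sigma$ has total mass $1$, we have $w_q>0$ for some $q\ge2$.

For $m\ge1$, apply (b) with $\beta=1/q$ and $a=q^{m-1}$. The solutions of
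$a\alpha=\beta$ in $\T$ are the $a$ fractions $(1+qt)/q^m$ with $0\le t<a$.
They are all reduced, so each has mass $w_{q^m}$. Hence $w_q\le a^2w_{q^m}$,
that is,
\[
 q^{2m}w_{q^m}\ge q^2w_q.
\]
Keeping only the atoms at $1/q,1/q^2,\dots$, we find that
\[
 \int_{(0,1)}\alpha^{-2}\,d\sigma(\alpha)\ge\sum_{m\ge1}q^{2m}w_{q^m}
 \ge\sum_{m\ge1}q^2w_q=\infty,
\]
contradicting (a).

The finite sequences of discrepancy at most $C$ are closed under taking
prefixes, so they form a subtree of the binary tree. We have just shown that
it has no infinite branch. By K\H{o}nig's lemma it is finite.
\end{proof}

In particular, the Erd\H{o}s discrepancy conjecture holds for $C=2$.
Table~\ref{tab:proofs} compares the three proofs of this fact.

\begin{table}[ht]\centering
\begin{tabular}{@{}llll@{}}
\toprule
Proof & Bounds & Maximal length & Main input\\
\midrule
Konev--Lisitsa~\cite{KL2} & $C=2$ & $1160$ & $850$~MB certificate\\
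Tao~\cite{TaoEDP} & all $C$ & finite & logarithmic Elliott theorem\\
This article & all $C$ & finite & Dirichlet, Vinogradov\\
\bottomrule
\end{tabular}
\caption{Proofs that sequences of discrepancy $2$ have bounded length}
\label{tab:proofs}
\end{table}

\section{Conclusions}\label{sec:conclusions}
The conjecture follows from three incompatible properties of one measure on
the circle. The saving over the route through the Elliott theorem lies in the
treatment of rational frequencies. On that route, one class of multiplicative
functions needs the short interval theorems at these frequencies, and the
remaining class needs an analysis of characters. Here the discrepancy
hypothesis itself excludes the frequency $0$, and
Theorem~\ref{th:measure}(b) carries any other rational atom towards $0$, where
the same hypothesis excludes it.

The price is that the limits taken along the way discard all numerical
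information. That $1160$ terms are possible for $C=2$ can be checked directly
on the sequence printed in~\cite{KL2}. That $1161$ terms are impossible is, to
our knowledge, still proved only by computer.

\appendix
\section{Proof of a technical result}\label{sec:proofs}
Given an infinite $\pm1$ sequence $(x_n)$ of discrepancy at most $C$, we
construct the random variables used in Section~\ref{sec:encoding}.

\begin{proof}[Proof of Proposition~\ref{prop:process}]
Put $s_N=\sum_{m\le N}1/m$. For $N\ge2$, choose independent random integers
$n$ and $d$ as follows. Let $\Prob(n=m)=1/(ms_N)$ for $1\le m\le N$, and let
$d=\prod_{p\le N}p^{u_p}$, where the exponents $u_p$ are independent and
uniform on $\{0,\dots,N-1\}$. Write $U\approx V$ if the total variation
distance $\sup_A|\Prob(U\in A)-\Prob(V\in A)|$ tends to $0$ as $N\to\infty$.
For fixed $a\ge1$ and $N\ge a$ we have three estimates.
\begin{enumerate}
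\item $n+1\approx n$. Indeed, $\Prob(n=m)$ exceeds $\Prob(n+1=m)$ only for
$m=1$, so the distance is $1/s_N$.
\item $ad\approx d$. Multiplication by a prime $p\le N$ shifts one exponent by
$1$, and so moves the law of $d$ by $1/N$. Apply this once for each prime
factor of $a$, counted with multiplicity.
\item If $n'$ has the law of $n/a$ conditional on $a\mid n$, then
$n'\approx n$. Indeed, $\Prob(n'=m)$ is proportional to $1/m$ for $m\le N/a$.
So $n'$ has the law of $n$ conditional on $n\le N/a$, an event whose
probability $s_{\lfloor N/a\rfloor}/s_N$ tends to $1$.
\end{enumerate}

Put $X_j^N=x_{d(n+j)}$ and $R_a^N=n\bmod a$. These are countably many
variables, each with a fixed finite range. By a diagonal argument, all their
finite-dimensional joint laws converge along some sequence $N\to\infty$. By
Kolmogorov's extension theorem, the limits are the joint laws of random
variables $X_j$ and $R_a$. We check the four properties.

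(i) By (\ref{eq:segment}), the bound holds for every $N$, and hence in the
limit.

(ii) The substitution in question amounts to replacing $(d,n)$ by $(d,n+1)$,
and $(d,n+1)\approx(d,n)$ by the first estimate.

(iii) By (ii), the law of $R_a$ is invariant under adding $1$, so it is
uniform. Likewise, for distinct primes $p_1,\dots,p_r$, the law of
$(R_{p_1},\dots,R_{p_r})$ is invariant under adding $(1,\dots,1)$. This element
generates $\prod_i\Z/p_i\Z$ by the Chinese remainder theorem, so the law is
uniform on the product.

(iv) Conditional on $R_a^N=0$, the sequence $(X^N_{aj})_{j\ge0}$ has the law
of $(x_{ad(n'+j)})_{j\ge0}$, with $n'$ independent of $d$. By the second and
third estimates, $(ad,n')\approx(d,n)$. So this law is at distance $o(1)$ from
that of $(X_j^N)_{j\ge0}$. Along the chosen sequence
$\Prob(R^N_a=0)\to1/a>0$, so the finite-dimensional conditional laws also
converge to those of the limit, and (iv) follows.
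\end{proof}

\end{document}
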